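\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\ev}{\mathcal E}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}

\title{Minimal Resolutions of General Points on Projective Varieties\\
via Stable Bundles and First-Order Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Musta\c{t}\u{a} extended the minimal resolution conjecture (MRC) from projective space to a projective variety $X\subset\PP^N$. It predicts that the two rows which $\gamma\gg0$ general points add to the Betti table of $X$ never overlap. In dimension at least two it was known for projective space and for a few surfaces, and it is false for curves of large degree and genus at least four. Treating it as an interpolation problem, we prove that every slope-stable vector bundle on a smooth complex projective variety of dimension $n\geq2$ has, in all sufficiently high twists, an evaluation map of maximal rank at any number of general points. For $n\geq3$ it follows that the MRC holds whenever $M=\Omega_{\PP^N}(1)|_X$ is stable. On surfaces the same is true under a condition on one multiplication map, and an example shows that some condition is needed. The MRC fails whenever $M$ is not semistable. In particular, it holds for every smooth variety of dimension at least two embedded by a high power of an ample line bundle, for all smooth complete intersections of dimension at least three, for all smooth surfaces in $\PP^3$ of degree at least four, and for all linearly normal K3 surfaces.
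\end{abstract}

\section{Introduction}\label{sec:intro}
Let $X\subset\PP^N$ be a smooth connected nondegenerate complex projective variety of dimension $n$, with Hilbert polynomial $P$. Put $V=H^0(\PP^N,\cO(1))$ and $S=\Sym V$. A finite set $\Gamma\subset X$ has graded Betti numbers
\[
b_{i,j}(\Gamma)=\dim\Tor^S_i(S/I_\Gamma,\C)_{i+j},
\]
displayed in column $i$ and row $j$ of its Betti table.

Suppose that $\Gamma$ consists of $\gamma\gg0$ general points, and define $d$ by
\begin{equation}\label{eq:range}
P(d-1)\leq\gamma<P(d).
\end{equation}
The table of $\Gamma$ is then the table of $X$ with two further rows, numbered $d-1$ and $d$~\cite{mustata}. The Hilbert function determines only the differences $b_{i+1,d-1}-b_{i,d}$, which equal
\begin{equation}\label{eq:Q}
Q_i=\sum_{j=0}^i(-1)^j\binom{N+1}{i-j}P(d+j)-\gamma\binom Ni .
\end{equation}
The \emph{minimal resolution conjecture} (MRC), due to Lorenzini~\cite{lorenzini} for $X=\PP^N$ and to Musta\c{t}\u{a}~\cite{mustata} in general, predicts that
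\begin{equation}\label{eq:mrc}
b_{i+1,d-1}(\Gamma)=\max\{Q_i,0\},\qquad b_{i,d}(\Gamma)=\max\{-Q_i,0\}\qquad(0\leq i\leq N).
\end{equation}
Some lower bound on $\gamma$ is unavoidable, since small counterexamples exist already in projective space~\cite{epsw}. We say that \emph{the MRC holds for $X$} if \eqref{eq:mrc} is true for all sufficiently large $\gamma$.

\subsection{Known regimes and the maximal-rank problem}
Earlier results divide by dimension, as shown in Table~\ref{tab:known}.

\begin{table}[!ht]
\centering\small
\caption{The MRC for large sets of general points.}\label{tab:known}
\begin{tabular}{lll}
\toprule
Reference & Variety & MRC\\
\midrule
Farkas--Musta\c{t}\u{a}--Popa~\cite{fmp} & Canonical curves & Holds\\
Farkas--Musta\c{t}\u{a}--Popa~\cite{fmp} & Curves of genus $\geq4$ and large degree & Fails\\
Farkas--Larson~\cite{fl} & General Brill--Noether curves of degree $\geq2N$ & Holds\\
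Hirschowitz--Simpson~\cite{hs} & Projective space & Holds\\
Giuffrida--Maggioni--Ragusa~\cite{gmr} & Smooth quadric surface & Holds\\
\cite{casanellas,mp,mrpl} & Smooth cubic surfaces & Holds\\
Boij et al.~\cite{bmmn} & General quartic surface & Holds\\
\midrule
Here (Thm.~\ref{thm:main}) & $n\geq3$, $M$ stable & Holds\\
Here (Thm.~\ref{thm:main}) & $n=2$, $M$ stable, condition (A) & Holds\\
Here (Thm.~\ref{thm:main}) & $n\geq2$, $M$ not semistable & Fails\\
\bottomrule
\end{tabular}
\end{table}

Both regimes are governed by the kernel bundle $M=\Omega_{\PP^N}(1)|_X$, which has rank $N$ and sits in the sequence
\begin{equation}\label{eq:M}
0\longrightarrow M\longrightarrow V\otimes\cO_X\longrightarrow\cO_X(1)\longrightarrow0 .
\end{equation}
The $i$th assertion in \eqref{eq:mrc} says that evaluating the sections of $\Lambda^iM(d)$ at $\Gamma$ gives a matrix of maximal rank (Proposition~\ref{prop:koszul}). On a curve, this is essentially the existence of a theta divisor for $\Lambda^iM$. Stability of $M$ does not guarantee one, which accounts for the counterexamples in~\cite{fmp}.

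In higher dimension, the known proofs use the geometry of the particular variety. Hirschowitz and Simpson~\cite{hs} run a Horace induction through the bundles $\Omega^i$ on linear subspaces. The results on cubic and quartic surfaces use liaison, and partial results for del Pezzo surfaces appear in~\cite{delpezzo}. To our knowledge, the MRC was open for surfaces of degree at least five in $\PP^3$, and no criterion applied to arbitrary varieties of dimension at least two.

\subsection{Main results and proof overview}
Stability always means slope stability with respect to $\cO_X(1)$. Consider the following condition, which restricts only surfaces:
\begin{itemize}
\item[(A)] $n\geq3$, or $N\leq3$, or the multiplication map $V\otimes H^0(K_X(1))\to H^0(K_X(2))$ is surjective.
\end{itemize}

\begin{theorem}[Stability criterion for the MRC]\label{thm:main}
Let $X\subset\PP^N$ be smooth, connected and nondegenerate, of dimension $n\geq2$.
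\begin{enumerate}
\item If $M$ is stable and \textup{(A)} holds, then the MRC holds for $X$.
\item If $M$ is not semistable, then for every large $d$ the case $i=1$ of \eqref{eq:mrc} fails for some $\gamma$ in the range \eqref{eq:range}.
\end{enumerate}
\end{theorem}
\begin{proof}
Under the hypotheses of part 1), every $\Lambda^iM$ is stable by Proposition~\ref{prop:wedge}. Theorem~\ref{thm:interp} gives maximal rank for these finitely many bundles, and Proposition~\ref{prop:koszul} converts this into \eqref{eq:mrc}. Part 2) is Proposition~\ref{prop:unstable}.
\end{proof}

\begin{corollary}[Families satisfying the MRC]\label{cor:families}
The MRC holds for each of the following.
\begin{enumerate}
\item Any smooth projective variety of dimension $n\geq2$ embedded by $|A^k|$, where $A$ is ample and $k\gg0$.
\item Any smooth nondegenerate $X$ with $n\geq3$ whose Picard group is generated by $\cO_X(1)$. This includes smooth complete intersections and Pl\"ucker-embedded Grassmannians of dimension at least three.
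\item Any smooth surface of degree at least four in $\PP^3$.
\item Any K3 surface embedded by a complete linear system.
\end{enumerate}
\end{corollary}

The proof is in Section~\ref{subsec:families}. Part 1) is the opposite of what happens for curves.

The method comes from the work of Wang, Ma, Li, Zhang, Li, and Luo on regenerating codes~\cite[Sec.~III]{source}. To show that an interpolation determinant is nonzero, they degenerate it to a singular block matrix, identify the kernel and cokernel of that matrix, and match the two by a first-order perturbation. We follow these three steps. Our baseline places slightly too many points on a hypersurface and slightly too few away from it. Its cokernel then comes from the hypersurface and its kernel from the complement, and both have dimension bounded independently of $d$. Moving the first group of points off the hypersurface pairs them.

In~\cite{source} the first-order map is computed from explicit Koszul syzygies. That is not possible for an arbitrary bundle. We show instead that no kernel vector is orthogonal to a cokernel functional under all perturbations at once. This condition is heavily overdetermined, so an interpolation estimate with a bounded error suffices to check it.

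Two further ideas are borrowed. Specializing points to a divisor and releasing them to first order is the differential Horace method~\cite{hs,ah}. The bounded-error estimate adapts the stationarity argument of \AA dlandsvik~\cite{adlandsvik}, Nenashev~\cite{nenashev}, and Blomenhofer and Casarotti~\cite{bc}, with stability replacing the irreducibility hypothesis of~\cite{bc}.

Section~\ref{sec:model} translates Betti numbers into interpolation. Section~\ref{sec:framework} develops the lifting lemmas and the estimates, and Section~\ref{sec:interp} proves maximal rank for stable bundles. Section~\ref{sec:wedge} treats the exterior powers of $M$. Sections~\ref{sec:obstruction} and~\ref{sec:scope} give the obstructions and compare the results with earlier work, and Section~\ref{sec:conclusion} lists open cases.

\section{The Evaluation Matrix and Its Syzygy Meaning}\label{sec:model}
\subsection{Slopes and evaluation maps}
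Write $H=c_1(\cO_X(1))$. A torsion-free sheaf $F$ has slope $\mu(F)=c_1(F)\cdot H^{n-1}/\rank F$. A bundle $E$ is \emph{stable} if $\mu(F)<\mu(E)$ for all subsheaves with $0<\rank F<\rank E$, and \emph{semistable} if the weak inequality holds. For a finite set $\Gamma$, let
\[
\ev_\Gamma(E):H^0(E)\longrightarrow\bigoplus_{x\in\Gamma}E_x
\]
be evaluation in the fibers. For a subspace $W\subseteq H^0(E)$ and a tuple $x=(x_1,\ldots,x_s)$, let $W(-x)$ be the space of sections in $W$ that vanish at every $x_j$. ``General'' refers to a dense Zariski-open set of tuples.

\subsection{Betti numbers as kernels and cokernels}
The following translation is known~\cite{mustata,fmp}. We include the proof for large $d$.

\begin{proposition}[Syzygy and interpolation criterion]\label{prop:koszul}
Let $d\gg0$, let $\gamma$ satisfy \eqref{eq:range}, and let $\Gamma$ be general. Then
\[
b_{i+1,d-1}(\Gamma)=\dim\ker\ev_\Gamma(\Lambda^iM(d)),\qquad
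b_{i,d}(\Gamma)=\dim\coker\ev_\Gamma(\Lambda^iM(d)),
\]
and the difference of these numbers is $Q_i$.
\end{proposition}
\begin{proof}
Take $d$ so large that $S/I_X$ has no Betti numbers in rows $\geq d-1$, that $(S/I_X)_t=H^0(\cO_X(t))$ has dimension $P(t)$ for $t\geq d-1$, and that no $\Lambda^iM(d)$ has higher cohomology. Let $J=I_\Gamma/I_X$, and let $\mathcal I\subset\cO_X$ be the ideal sheaf of $\Gamma$. General points impose the maximal number of conditions on any space of sections of a line bundle. Hence $J_t=0$ for $t<d$, while $J_t=H^0(\mathcal I(t))$ for $t\geq d$ and $H^1(\mathcal I(d))=0$.

The long exact sequence of $\Tor$ identifies the two Betti numbers with the dimensions of $\Tor_i(J,\C)_{i+d}$ and $\Tor_{i-1}(J,\C)_{i+d}$. These are the homology groups at the first two nonzero terms of the Koszul complex
\[
0\to\Lambda^iV\otimes J_d\to\Lambda^{i-1}V\otimes J_{d+1}\to\Lambda^{i-2}V\otimes J_{d+2}.
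\]
Tensor the sequences
\begin{equation}\label{eq:wedgeseq}
0\to\Lambda^iM\to\Lambda^iV\otimes\cO_X\to\Lambda^{i-1}M(1)\to0
\end{equation}
with twists of $\mathcal I$. The first homology group is $H^0(\Lambda^iM\otimes\mathcal I(d))$. The second is the cokernel of $\Lambda^iV\otimes J_d\to H^0(\Lambda^{i-1}M\otimes\mathcal I(d+1))$, which equals $H^1(\Lambda^iM\otimes\mathcal I(d))$ because $H^1(\mathcal I(d))=0$. Since $H^1(\Lambda^iM(d))=0$, these are the kernel and cokernel of evaluation. Finally, \eqref{eq:wedgeseq} shows that the sum in \eqref{eq:Q} is $\chi(\Lambda^iM(d))$.
\end{proof}

\subsection{Example: quintic surfaces}
For a smooth quintic in $\PP^3$ we have $P(d)=\frac52d(d-1)+5$. Write $\gamma=P(d)-t$ with $1\leq t\leq5d-5$. Then
\[
(Q_0,Q_1,Q_2,Q_3)=(t,\ 3t-5d,\ 3t-10d+5,\ t-5d+5).
\]
When $3t=5d$, the MRC requires a square matrix of order $3\gamma$ to be invertible. Corollary~\ref{cor:families} shows that it is, for all large $d$ and on every smooth quintic.

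\section{The Perturbation--Stability Framework}\label{sec:framework}
Throughout this section, $X$ is smooth, connected and projective of dimension $n\geq1$, the line bundle $\cO_X(1)$ is very ample, and $E$ is a stable bundle of rank $e$.

\subsection{Schur lifting for rectangular matrices}
The first lemma is the rectangular form of the lifting lemma in~\cite[Sec.~III]{source}.

\begin{lemma}[First-order lifting]\label{lem:lift}
Let $\A(t)=\A_0+t\A_1+O(t^2)$ be a holomorphic family of matrices, and let $\overline\A_1:\ker\A_0\to\coker\A_0$ be induced by $\A_1$. For small $t\neq0$,
\[
\rank\A(t)\geq\rank\A_0+\rank\overline\A_1 .
\]
\end{lemma}
\begin{proof}
Choose bases in which $\A_0$ has an identity block at the upper left and zeros elsewhere. That block stays invertible for small $t$, and the two off-diagonal blocks are $O(t)$. The Schur complement is therefore $t(\overline\A_1+O(t))$, whose rank is at least $\rank\overline\A_1$ for small $t\neq0$.
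\end{proof}

Applied to a linear family, it gives a classical fact about spaces of matrices of bounded rank; compare~\cite{flanders}.

\begin{lemma}[Pairings without common zeros]\label{lem:pairing}
Let $\beta_1,\ldots,\beta_m$ be bilinear forms on a product $K\times R$ of finite-dimensional spaces. Suppose that they have no common zero $(\tau,\lambda)$ with $\tau\neq0$ and $\lambda\neq0$. Then some linear combination of them has rank $\min\{\dim K,\dim R\}$.
\end{lemma}
\begin{proof}
Let $\beta$ be a combination of the largest rank. If this rank is less than both dimensions, there are nonzero $\tau$ and $\lambda$ with $\beta(\tau,\cdot)=0$ and $\beta(\cdot,\lambda)=0$. Choose $i$ with $\beta_i(\tau,\lambda)\neq0$. By Lemma~\ref{lem:lift}, $\beta+t\beta_i$ has larger rank for small $t\neq0$, a contradiction.
\end{proof}

\subsection{The section margin of a stable bundle}
We use the restriction theorem of Mehta and Ramanathan~\cite{mr}, \cite[Thm.~7.2.8]{hl} in this form: \emph{if $n\geq2$, there are $k\geq1$ and a smooth connected $Z\in|\cO_X(k)|$ such that $E|_Z$ is stable.} Define the \emph{margin}
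\[
\delta_E(d)=\min_{F}\Bigl\{\frac{\rank F}{e}\,h^0(E(d))-h^0(F(d))\Bigr\},
\]
where $F$ ranges over the subsheaves with $0<\rank F<e$. It lies in $\frac1e\mathbb Z$ for $e\geq2$, and we set $\delta_E=+\infty$ for $e=1$. Estimates of the next kind are familiar from moduli theory~\cite[Sec.~4.4]{hl}.

\begin{lemma}[Growth of the margin]\label{lem:margin}
We have $\delta_E(d)>0$ for $d\gg0$. If $n\geq2$, then $\delta_E(d)\to\infty$.
\end{lemma}
\begin{proof}
Assume $e\geq2$. Let $X$ first be a curve of genus $g$, and take $d$ with $H^1(E(d))=0$ and $h^0(E(d))>eg$. We prove $h^0(F(d))<\frac fe h^0(E(d))$ by induction on $f=\rank F$. If $H^1(F(d))=0$, this follows from stability and Riemann--Roch. Otherwise Serre duality gives a nonzero map $F(d)\to K_X$, whose kernel has rank $f-1$. Hence
\[
h^0(F(d))\leq\tfrac{f-1}{e}h^0(E(d))+g<\tfrac fe h^0(E(d)).
\]

For $n\geq2$, choose $Z$ as above and use induction on $n$. It suffices to consider saturated $F$. Then $E/F$ is torsion-free, so $F|_Z$ is a subsheaf of $E|_Z$ of rank $f$, and
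\[
h^0(F(d))\leq h^0(F(d-k))+h^0(F(d)|_Z).
\]
For $E$ itself equality holds when $d\gg0$. Thus, for all large $d$,
\[
\delta_E(d)\geq\delta_E(d-k)+\delta_{E|_Z}(d)\geq\delta_E(d-k)+1/e .\qedhere
\]
\end{proof}

\subsection{Interpolation up to a bounded window}
The next lemma applies to every subspace of small codimension, with no genericity assumption.

\begin{lemma}[Bounded window]\label{lem:window}
Let $W\subseteq H^0(E(d))$ satisfy $\codim W<\delta_E(d)$. Evaluation of $W$ at $s$ general points is surjective if $se\leq\dim W-e^2$, and injective if $se\geq\dim W+e^2$.
\end{lemma}
\begin{proof}
For $x\in X^s$, let $F(x)\subseteq E$ be the saturated subsheaf such that $W(-x)$ spans the generic fiber of $F(x)(d)$. Let $v_s$ and $a_s$ be the values of $\dim W(-x)$ and $\rank F(x)$ for general $x$. One further general point imposes $a_s$ conditions, so $a_s=v_s-v_{s+1}$. The sequence $(a_s)$ is nonincreasing, and $a_s=0$ exactly when $v_s=0$.

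We claim that $a_s=a_{s+1}=f$ is impossible for $0<f<e$. Suppose otherwise. The sheaf attached to a general $(s+1)$-tuple is contained in the sheaf attached to each of its $s$-element subtuples. These sheaves are saturated and have the same rank, so they coincide. Replacing one point at a time gives $F(x)=F(x')$ for general $(x,x')\in X^s\times X^s$. Hence there is a fixed sheaf $F$ of rank $f$ with $F(x)=F$ for general $x$.

Put $W'=W\cap H^0(F(d))$. For general $x$ we have $W'(-x)=W(-x)$, and this space generically generates $F(d)$. So does the larger space $W'(-x_1-\cdots-x_j)$ for each $j<s$. Each successive general point therefore imposes exactly $f$ conditions on $W'$, and
\[
\dim W'-sf=v_s\geq\tfrac fe\,v_s\geq\tfrac fe(\dim W-se).
\]
Thus $h^0(F(d))\geq\dim W'\geq\frac fe\dim W$. This gives $\delta_E(d)\leq\frac fe\codim W$, contrary to the hypothesis. The claim follows.

Let $s_0$ be the first index with $a_{s_0}<e$. From $s_0$ on, the sequence decreases strictly until it reaches zero. Consequently
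\[
0\leq\dim W-s_0e=v_{s_0}\leq\binom e2,\qquad v_{s_0+e-1}=0 .
\]
If $se\leq\dim W-e^2$, then $s\leq s_0$ and evaluation is surjective. If $se\geq\dim W+e^2$, then $s\geq s_0+e$ and evaluation is injective.
\end{proof}

We need injectivity simultaneously for all members of a family of subspaces. One extra point pays for each parameter.

\begin{lemma}[Uniform injectivity]\label{lem:uniform}
Let $(W_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of subspaces of $H^0(E(d))$, with $\dim\Lambda\leq b$. Suppose that for each $\lambda$ we have $W_\lambda(-y)=0$ for general $y\in X^s$. Then a general $y\in X^{s+b}$ satisfies $W_\lambda(-y)=0$ for all $\lambda$.
\end{lemma}
\begin{proof}
The set $\Sigma=\{(\lambda,y):W_\lambda(-y)\neq0\}$ is closed in $\Lambda\times X^{s+b}$. Let $Y$ be an irreducible component of its fiber over some $\lambda$, and suppose that $Y$ has codimension at most $b$ in $X^{s+b}$.

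Let $k_j$ be the function field of the image of $Y$ in the first $j$ factors. The nonnegative integers $n-\operatorname{trdeg}(k_j/k_{j-1})$ sum to at most $b$, so at least $s$ of them vanish. Choose $s$ such indices. At each of them, the corresponding point has transcendence degree $n$ over all earlier points, and hence over the earlier chosen points. So $Y$ dominates the product of these $s$ factors. Then $W_\lambda(-y)\neq0$ for general $y\in X^s$, a contradiction.

Every fiber of $\Sigma\to\Lambda$ therefore has codimension at least $b+1$. It follows that $\dim\Sigma<\dim X^{s+b}$, so $\Sigma$ does not dominate $X^{s+b}$.
\end{proof}

\section{The Evaluation Matrix of a Stable Bundle}\label{sec:interp}
\begin{theorem}[Maximal rank in high twists]\label{thm:interp}
Let $X$ be a smooth connected complex projective variety of dimension $n\geq2$, with $\cO_X(1)$ very ample, and let $E$ be a stable vector bundle. There is $d_0$ such that, for every $d\geq d_0$ and every $\gamma$, the map $\ev_\Gamma(E(d))$ is injective or surjective for a general set $\Gamma$ of $\gamma$ points.
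\end{theorem}

\begin{proof}
Let $e=\rank E$, and fix the constants
\[
b=3e^2,\qquad q=8e^3 .
\]
Choose a smooth connected $Z=\{u=0\}\in|\cO_X(k)|$ with $E|_Z$ stable. The following hold for all large $d$:
\begin{itemize}
\item[(i)] $H^1(E(d-k))=0$;
\item[(ii)] $\delta_{E|_Z}(d)>0$ and $\delta_E(d-k)>q$;
\item[(iii)] evaluation of $E(d)$ and of $E(d-k)$ at any set of at most $q$ points is surjective.
\end{itemize}
Here (i) is Serre vanishing and (ii) is Lemma~\ref{lem:margin}. For (iii), some twist of $E$ is globally generated, and forms of degree $q-1$ separate any $q$ points.

Put $w=h^0(E(d))$, $w'=h^0(E(d-k))$ and $w''=h^0(E(d)|_Z)$. By (i), restriction to $Z$ is surjective with kernel $u\,H^0(E(d-k))$, so $w=w'+w''$. Surjectivity of evaluation persists when points are removed, and injectivity persists when points are added. It is therefore enough to treat $\gamma=\lfloor w/e\rfloor$ and $\gamma=\lceil w/e\rceil$. In both cases $|\gamma e-w|<e$. Since maximal rank is an open condition, one configuration of maximal rank suffices.

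\emph{Step 1: the singular baseline.}
Let $m$ be the least integer with $me\geq w''+e^2+e$, and put $s=\gamma-m$. Then
\begin{equation}\label{eq:counts}
e^2+e\leq me-w''<e^2+2e\leq b,\qquad w'-e^2-3e<se<w'-e^2 .
\end{equation}
The lower bound on $se$ gives
\begin{equation}\label{eq:slack}
(s-b)e>w'-7e^3\geq(w'-q)+e^2 .
\end{equation}
Since $w'\geq q$ by (iii), we have $s>b$.

Fix general points $z_1,\ldots,z_m\in Z$, and then choose general points $y_1,\ldots,y_s\in X\setminus Z$. Let $\A_0$ be evaluation of $E(d)$ at all $\gamma$ points. It is block triangular, with the diagonal blocks of Table~\ref{tab:blocks}. Their ranks follow from Lemma~\ref{lem:window}, applied on $Z$ and on $X$, together with (ii) and \eqref{eq:counts}.

\begin{table}[!ht]
\centering\small
\caption{Diagonal blocks of the baseline.}\label{tab:blocks}
\begin{tabular}{llll}
\toprule
Sections & Points & Evaluation & Defect\\
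\midrule
$H^0(E(d)|_Z)$ & $z_1,\ldots,z_m$ & Injective & Cokernel $R^*$\\
$H^0(E(d-k))$ & $y_1,\ldots,y_s$ & Surjective & Kernel $K$\\
\bottomrule
\end{tabular}
\end{table}

Explicitly, $K=H^0(E(d-k))(-y)$ and
\[
R=\Bigl\{\lambda=(\lambda_i)\in\bigoplus_{i=1}^mE(d)_{z_i}^*:\ \sum_i\lambda_i(\sigma(z_i))=0\text{ for all }\sigma\in H^0(E(d))\Bigr\}.
\]
By \eqref{eq:counts}, $\dim R=me-w''<b$. The space $R$ does not depend on the $y_j$.

A section killed by $\A_0$ vanishes on $Z$, by injectivity of the first block. Hence $\ker\A_0=uK$. Now let a functional on the target annihilate the image of $\A_0$. Testing it on the sections $u\tau$ shows that its components at the $y_j$ vanish, by surjectivity of the second block. Hence $(\coker\A_0)^*=R$.

\emph{Step 2: the first-order map.}
Trivialize $E$ and $\cO_X(1)$ near each $z_i$. Since $Z$ is smooth, for any $c\in\C^m$ there are holomorphic arcs $z_i(t)$ in $X$ with
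\[
z_i(0)=z_i,\qquad u(z_i(t))=c_it+O(t^2).
\]
Let $\A(t)$ be evaluation at the points $z_i(t)$ and $y_j$. For $\tau\in K$, the value of $u\tau$ at $z_i(t)$ is $tc_i\tau(z_i)+O(t^2)$. The induced map $\overline\A_1$ is therefore the pairing $\sum_ic_i\beta_i$ on $K\times R$, where
\begin{equation}\label{eq:beta}
\beta_i(\tau,\lambda)=\lambda_i(\tau(z_i)).
\end{equation}

\emph{Step 3: no common zeros.}
For each $q$-element set $I\subseteq\{1,\ldots,m\}$, let $\Lambda_I\subseteq\PP(R)$ be the open set where $\lambda_i\neq0$ for all $i\in I$. By (iii), every nonzero $\lambda\in R$ has more than $q$ nonzero components. The finitely many sets $\Lambda_I$ thus cover $\PP(R)$. For $[\lambda]\in\Lambda_I$, put
\[
W_{I,\lambda}=\{\tau\in H^0(E(d-k)):\lambda_i(\tau(z_i))=0\text{ for all }i\in I\}.
\]
By (iii) again, this space has codimension exactly $q$, which is less than $\delta_E(d-k)$. Lemma~\ref{lem:window} and \eqref{eq:slack} show that, for each fixed $\lambda$, evaluation of $W_{I,\lambda}$ at $s-b$ general points is injective.

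These spaces form an algebraic family over $\Lambda_I$, and $\dim\Lambda_I<b$. By Lemma~\ref{lem:uniform}, our general $y\in X^s$ satisfies
\[
K\cap W_{I,\lambda}=W_{I,\lambda}(-y)=0\qquad\text{for all $I$ and all }[\lambda]\in\Lambda_I .
\]
A common zero $(\tau,\lambda)$ of the forms \eqref{eq:beta} with $\lambda\neq0$ has $\tau\in K\cap W_{I,\lambda}$ for some $I$. Hence $\tau=0$.

\emph{Step 4: the lift.}
By Lemma~\ref{lem:pairing}, some $c$ makes $\overline\A_1$ injective or surjective. By Lemma~\ref{lem:lift}, the matrix $\A(t)$ is then injective or surjective for small $t\neq0$.
\end{proof}

\section{Exterior Powers of the Kernel Bundle}\label{sec:wedge}
We return to a nondegenerate $X\subset\PP^N$ of dimension $n\geq2$. To apply Theorem~\ref{thm:interp}, we pass from stability of $M$ to stability of its exterior powers.

\subsection{Second powers and holonomy}
A bundle is \emph{simple} if its only endomorphisms are scalars.

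\begin{lemma}[Simplicity in degree two]\label{lem:simple}
The bundles $M$ and $\Sym^2M$ are simple. So is $\Lambda^2M$, provided that $n\geq3$ or that the multiplication map in \textup{(A)} is surjective.
\end{lemma}
\begin{proof}
Put $T=M^*$. Dualizing \eqref{eq:M} gives exact sequences
\begin{gather*}
0\to\cO_X(-1)\to V^*\otimes\cO_X\to T\to0,\\
0\to V^*\otimes\cO_X(-1)\to\Sym^2V^*\otimes\cO_X\to\Sym^2T\to0,\\
0\to T(-1)\to\Lambda^2V^*\otimes\cO_X\to\Lambda^2T\to0 .
\end{gather*}
Kodaira vanishing gives $H^j(\cO_X(-t))=0$ for $j<n$ and $t>0$. Hence $H^0(T)=V^*$, $H^0(\Sym^2T)=\Sym^2V^*$, $H^0(T(-1))=0$, and
\[
H^1(T(-1))=\ker\bigl(H^2(\cO_X(-2))\to V^*\otimes H^2(\cO_X(-1))\bigr).
\]
This kernel vanishes for $n\geq3$. For $n=2$ it is Serre dual to the cokernel of the map in (A). Under either hypothesis, $H^0(\Lambda^2T)=\Lambda^2V^*$.

Let $\hat x\in V^*$ represent $x\in X$. An endomorphism of $\Sym^2T$ acts on $\Sym^2V^*$ and preserves the space $\hat xV^*$ of sections vanishing at $x$. For $x\neq y$ we have $\hat xV^*\cap\hat yV^*=\C\,\hat x\hat y$, so $\hat x\hat y$ is an eigenvector. There are finitely many eigenspaces, and the variety of pairs $x\neq y$ is irreducible. All these products therefore lie in one eigenspace. They span $\Sym^2V^*$ because $X$ is nondegenerate. The endomorphism thus acts as a scalar on the global sections, which generate the bundle.

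The same argument applies to $T$ with the eigenvectors $\hat x$, and to $\Lambda^2T$ with the eigenvectors $\hat x\wedge\hat y$.
\end{proof}

We use the following standard facts. A stable bundle carries a Hermite--Einstein metric~\cite{uy}, and its tensor, symmetric, exterior and dual bundles inherit one. A Hermite--Einstein bundle is a direct sum of stable bundles of equal slope, and its holomorphic endomorphisms are exactly the parallel ones~\cite{kobayashi}. Hence such a bundle is stable if and only if it is simple, and this holds if and only if its holonomy representation is irreducible. See also~\cite{bk}. The group-theoretic step below is Larsen's alternative~\cite{katz}.

\begin{proposition}[Stability of all exterior powers]\label{prop:wedge}
If $M$ is stable and \textup{(A)} holds, then $\Lambda^iM$ is stable for $0\leq i\leq N$.
\end{proposition}
\begin{proof}
If $N\leq3$, each $\Lambda^iM$ is a line bundle, $M$, or $M^*(-1)$. Otherwise Lemma~\ref{lem:simple} applies to both second powers. Let $U$ be a fiber of $M$, and let $G$ be the closure of the holonomy group in the unitary group of $U$. Then $\Sym^2U$ and $\Lambda^2U$ are irreducible $G$-modules of different dimensions, so
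\[
\dim\End_G(U\otimes U^*)=\dim\End_G(U\otimes U)=2 .
\]
Since $U\otimes U^*=\C\oplus\mathfrak{sl}(U)$, the module $\mathfrak{sl}(U)$ is irreducible. The traceless parts of the elements of the complexified Lie algebra of $G$ form a submodule of $\mathfrak{sl}(U)$. This submodule is zero or everything.

If it is zero, the curvature of $M$ is scalar, and then $2Nc_2(M)=(N-1)c_1(M)^2$ in real cohomology. But \eqref{eq:M} gives $c_2(M)=c_1(M)^2=H^2$, which is nonzero since $n\geq2$. So the submodule is all of $\mathfrak{sl}(U)$. Every $G$-invariant subspace of $\Lambda^iU$ is then $\mathfrak{sl}(U)$-invariant, and $\Lambda^iU$ is irreducible.
\end{proof}

Without (A), the Betti table is still determined.

\begin{corollary}[Betti numbers for any stable $M$]\label{cor:summands}
Let $M$ be stable, and write $\Lambda^iM=\bigoplus_aG_a$ with each $G_a$ stable. For $\gamma\gg0$ general points,
\[
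b_{i+1,d-1}=\sum_a\max\{\chi(G_a(d))-\gamma\rank G_a,\,0\},\qquad
b_{i,d}=\sum_a\max\{\gamma\rank G_a-\chi(G_a(d)),\,0\}.
\]
In particular, the case $i=1$ of \eqref{eq:mrc} holds.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:interp} to each summand and use Proposition~\ref{prop:koszul}.
\end{proof}

\subsection{Verification for the four families}\label{subsec:families}
For $f\geq1$, the Koszul differential $\Lambda^fV\to\Lambda^{f-1}V\otimes H^0(\cO_X(1))$ is injective, so $H^0(\Lambda^fM)=0$. Let $F\subset M$ have rank $f$, and write $\det F=\cO_X(-D)$. The inclusion
\[
\cO_X(-D)\subset\Lambda^fM\subset\Lambda^fV\otimes\cO_X
\]
is given by a tuple of sections of $\cO_X(D)$. If these were all proportional, a nonzero constant vector of $\Lambda^fV$ would be a section of $\Lambda^fM$. Therefore
\begin{equation}\label{eq:moving}
h^0(\cO_X(D))\geq2 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
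In each case we check the hypotheses of Theorem~\ref{thm:main}, part 1).

1) For $A$ ample and $k\gg0$, the kernel bundle of $|A^k|$ is stable with respect to $A$. This is a theorem of Ein, Lazarsfeld, and Mustopa for surfaces~\cite{elm}, and of Rekuski in every dimension~\cite{rekuski}. The map $H^0(A^k)\otimes H^0(K_X\otimes A^k)\to H^0(K_X\otimes A^{2k})$ is surjective for $k\gg0$, by Serre vanishing for the ideal of the diagonal in $X\times X$.

2) By \eqref{eq:moving}, $D=tH$ with $t\geq1$. For $f<N$ we obtain $\mu(F)\leq-H^n/f<-H^n/N=\mu(M)$. Complete intersections of dimension at least three have the required Picard group by the Grothendieck--Lefschetz theorem.

3) Let $X$ have degree $\kappa\geq4$. By \eqref{eq:moving}, a pencil in $|D|$ defines a nonconstant map of degree at most $D\cdot H$ from a general plane section to $\PP^1$. A smooth plane curve of degree $\kappa$ has gonality $\kappa-1$. Since $f\leq2$,
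\[
\mu(F)\leq-(\kappa-1)/2<-\kappa/3=\mu(M).
\]

4) Camere proved that the kernel bundle of an ample globally generated line bundle on a K3 surface is stable with respect to that line bundle~\cite{camere}. Here $K_X$ is trivial and the embedding is projectively normal~\cite{sd}, so the map in (A) is surjective.
\end{proof}

\section{Two Obstructions to Minimality}\label{sec:obstruction}
Both obstructions come from a subsheaf with too many sections.

\begin{proposition}[Unstable kernel bundles]\label{prop:unstable}
Suppose that $n\geq2$ and $M$ is not semistable. For $d\gg0$, the integer $\gamma=\lfloor\chi(M(d))/N\rfloor+1$ satisfies \eqref{eq:range}, and $\gamma$ general points have $b_{2,d-1}\neq0$ and $b_{1,d}\neq0$.
\end{proposition}
\begin{proof}
By \eqref{eq:M},
\[
\chi(M(d))/N=P(d)-\bigl(P(d+1)-P(d)\bigr)/N .
\]
Since $N\geq2$ and $\deg P\geq2$, this lies strictly between $P(d-1)$ and $P(d)-1$ for large $d$. So $\gamma$ satisfies \eqref{eq:range}. The map $\ev_\Gamma(M(d))$ is not surjective, because $\gamma N>\chi(M(d))$.

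Choose a saturated $F\subset M$ of rank $f$ with $\mu(F)>\mu(M)$. Riemann--Roch gives
\[
\frac{\chi(F(d))}{f}-\frac{\chi(M(d))}{N}=\frac{\mu(F)-\mu(M)}{(n-1)!}\,d^{n-1}+O(d^{n-2}).
\]
Hence $h^0(F(d))>\gamma f$ for large $d$, and some nonzero section of $F(d)$ vanishes on $\Gamma$. The map is therefore not injective either. Apply Proposition~\ref{prop:koszul}.
\end{proof}

On surfaces, condition (A) cannot simply be deleted.

\begin{example}[A surface with stable $M$ that violates the MRC]\label{ex:pfaffian}
Let $\phi$ be a ternary quartic that is annihilated by no quadratic differential operator, and let $I\subset\C[x,y,z]$ be its apolar ideal. The quotient is Gorenstein with Hilbert function $(1,3,6,3,1)$. Put $V=I_3$, of dimension seven, and $B=\cO_{\PP^2}(1)$.

\emph{The embedding.} Suppose that $V$ fails to separate a subscheme of length two. Then a nonzero functional supported on that subscheme kills $I_3$, so it is a derivative $\ell\circ\phi$ with $\ell$ linear. If $\ell'$ defines a line containing the subscheme, then $\ell\ell'\in I_2=0$, which is impossible. So $V$ embeds $X=\PP^2$ in $\PP^6$, with $\cO_X(1)=B^3$.

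\emph{The symplectic form.} The minimal resolution of $I$ is self-dual with last shift $7$, so a generator of degree $j$ corresponds to a syzygy of degree $7-j$. Since $I_2=0$, all generators are cubics and all first syzygies are linear. By the Buchsbaum--Eisenbud theorem~\cite{be}, the syzygy matrix may be taken skew-symmetric. It induces a skew isomorphism $M^*\simeq M\otimes B$, and hence an inclusion $B^{-1}\subset\Lambda^2M$.

\emph{Stability.} Measure degrees in units of $B$, so that $\mu(M)=-1/2$. By self-duality it suffices to test subsheaves of rank $f\leq3$. By \eqref{eq:moving}, a destabilizing one would have determinant $B^{-1}$ and rank $2$ or $3$. Rank $2$ would give a map $M^*\to M\otimes B\simeq M^*$ of generic rank two, contrary to Lemma~\ref{lem:simple}. Rank $3$ would give a nonzero section of $\Lambda^3M\otimes B$. This contradicts Green's vanishing theorem, which states that $H^0(\Lambda^pM\otimes B)=0$ for $p\geq h^0(B)$~\cite[Thm.~3.a.1]{green}.

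\emph{Failure of the MRC.} Put $\nu=h^0(B^{3d-1})=\binom{3d+1}2$. The number $\gamma=\nu-1$ satisfies \eqref{eq:range}, and
\[
\chi(\Lambda^2M(d))=21P(d)-7P(d+1)+P(d+2)=15\nu-21 .
\]
Thus $Q_2=-6$, and the MRC predicts $b_{3,d-1}=0$. But the subsheaf $B^{3d-1}\subset\Lambda^2M(d)$ has a nonzero section vanishing at any $\nu-1$ points. So $b_{3,d-1}\neq0$ for every large $d$.
\end{example}

\section{Comparisons and Scope}\label{sec:scope}
For $X=\PP^N$, Theorem~\ref{thm:main} recovers the theorem of Hirschowitz and Simpson~\cite{hs}. Their induction uses the particular behavior of $\Omega^i$ on hyperplanes. Our proof needs only stability, and it uses a single degeneration. Alexander and Hirschowitz~\cite{ah} work on arbitrary varieties, but their asymptotic theorem concerns multiple points and sections of a line bundle.

For surfaces in $\PP^3$, Corollary~\ref{cor:families} passes from general quartics~\cite{bmmn} to all smooth surfaces of degree at least four. The earlier results on surfaces remain stronger in one respect: they cover explicit ranges of $\gamma$, whereas we do not compute the threshold $d_0$.

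The hypothesis $n\geq2$ enters Theorem~\ref{thm:interp} twice. It supplies a hypersurface on which points can move, and it makes the margin $\delta_E(d)$ exceed the constant $q$. Neither is available on a curve, in agreement with the counterexamples of~\cite{fmp}.

If $N$ and $\deg X$ are coprime, semistability of $M$ implies stability. Under (A), Theorem~\ref{thm:main} is then an equivalence: the MRC holds exactly when $M$ is stable.

\section{Conclusion}\label{sec:conclusion}
On a smooth variety of dimension at least two, high twists of a stable bundle have maximal rank at general points. This determines the Betti numbers of large general sets of points whenever the kernel bundle is stable. It proves the MRC for all such varieties of dimension at least three, and for all sufficiently high embeddings in dimension at least two.

In dimension at least three, the only smooth varieties left undecided are those for which $M$ is semistable but not stable. There the margin need not grow, and Step~3 of the main proof can break down. We also leave open an effective threshold for $\gamma$, and the extension to singular varieties and to positive characteristic.

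\end{document}
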